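\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\aut}{aut}

\begin{document}

\title{Thresholds for all factors in randomly perturbed hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$-graph $F$ and all sufficiently small $\alpha=\alpha(n)\ge0$, we determine the order of the number of random edges needed to create an $F$-factor in a $k$-graph of minimum vertex degree at least $\alpha\binom{n-1}{k-1}$. For constant $\alpha>0$, this answers a question of Chang, Han, Kohayakawa, Morris and Mota. For $\alpha=0$, it proves the conjecture of Johansson, Kahn and Vu on the threshold for $F$-factors. If every vertex of $F$ lies in a subgraph of maximum $1$-density, we also obtain the sharp threshold, both for $\alpha=0$ and for $n^{-c}\le\alpha=o(1)$.
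\end{abstract}

\maketitle

\section{Introduction}

\subsection{$F$-factors}
Fix $k\ge2$ and a $k$-uniform hypergraph (\emph{$k$-graph}) $F$ with $b$ vertices and $f\ge1$ edges. An \emph{$F$-tiling} is a family of vertex-disjoint copies of $F$, and it is an \emph{$F$-factor} if it covers every vertex. We always assume that $b$ divides $n$. We write $\delta(H)$ for the minimum vertex degree of $H$ and $H^{(k)}(n,p)$ for the binomial random $k$-graph. An event holds \emph{a.a.s.} if its probability tends to $1$ as $n\to\infty$.

For $I\subseteq V(F)$, let $e(I)$ be the number of edges of $F[I]$, and put
\[
 d=d^*(F):=\max\Big\{\frac{e(I)}{|I|-1}: I\subseteq V(F),\ |I|\ge2\Big\}.
\]
Call $I$ \emph{tight} if it attains this maximum. A \emph{petal at $v$} is a minimal tight set containing $v$. Let
\[
 s=s(F):=\max_{v\in V(F)}\ \min\{e(T): T\text{ is a petal at }v\},
\]
with the conventions $\min\emptyset=\infty$ and $x^{1/\infty}=1$. We say that $F$ is \emph{strictly balanced} if $V(F)$ is its only tight set, in which case $s=f$.

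Johansson, Kahn and Vu~\cite{JKV} conjectured that the threshold for an $F$-factor in the binomial random graph is $(\log n)^{1/s}n^{-1/d}$. They proved this for strictly balanced $k$-graphs, and up to a factor $n^{o(1)}$ in general. Gerke and McDowell~\cite{GM} settled the case of graphs with $s=\infty$. For strictly balanced $F$ the sharp threshold is also known. Kahn~\cite{Kahn} found it for a single edge, and couplings due to Riordan~\cite{Riordan}, Heckel~\cite{Heckel} and Burghart, Heckel, Kaufmann, M\"uller and Pasch~\cite{BHKMP} transfer his result to the other cases. To our knowledge, the conjecture has remained open for general $F$.

\subsection{Randomly perturbed graphs}
In the model of Bohman, Frieze and Martin~\cite{BFM}, random edges are added to a given host graph. Balogh, Treglown and Wagner~\cite{BTW} showed that if the host has linear minimum degree, then edge probability $Cn^{-1/d}$ yields an $F$-factor for every graph $F$. They also asked what happens for sublinear minimum degree. For Hamilton cycles, hosts of minimum degree $\alpha n$ with $\alpha=o(1)$ were studied by Hahn-Klimroth, Maesaka, Mogge, Mohr and Parczyk~\cite{HMMMP}, and the sharp threshold was found by Ma and Yan~\cite{MY}.

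\subsection{Randomly perturbed $k$-graphs}
Krivelevich, Kwan and Sudakov~\cite{KKS} treated perfect matchings in hosts of linear minimum codegree. The following theorem covers general $F$. Here $\alpha_F$ is the least Tur\'an density of the link of a vertex of $F$.

\begin{theorem}[Chang, Han, Kohayakawa, Morris and Mota~\cite{CHKMM}]\label{thm:old}
For every $\eps>0$ there is $C$ such that, if $\delta(H)\ge(\alpha_F+\eps)\binom{n-1}{k-1}$ and $p\ge Cn^{-1/d}$, then a.a.s.\ $H\cup H^{(k)}(n,p)$ has an $F$-factor.
\end{theorem}

These authors asked whether the term $\alpha_F$ is needed. Recently, Chang, Han, Morris and Sun~\cite{CHMS} showed that linear minimum \emph{codegree} is enough when $F$ is a clique and either $k=3$ or the clique is large in terms of $k$, and in four further cases. We show that $\alpha_F$ is never needed, even under a vertex degree condition.

\begin{theorem}\label{thm:dense}
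For every $F$ and $\eps>0$ there is $C$ such that, if $\delta(H)\ge\eps\binom{n-1}{k-1}$ and $p\ge Cn^{-1/d}$, then a.a.s.\ $H\cup H^{(k)}(n,p)$ has an $F$-factor.
\end{theorem}

This is one end of a result that covers all smaller degrees as well. Given $\alpha=\alpha(n)\ge0$, consider sequences of $n$-vertex $k$-graphs $H$ with $\delta(H)\ge\alpha\binom{n-1}{k-1}$. Call $p=p(n)$ \emph{sufficient} if, for every such sequence, $H\cup H^{(k)}(n,p)$ a.a.s.\ has an $F$-factor. Call $p$ \emph{insufficient} if, for some such sequence, it a.a.s.\ has none. Put
\[
 L:=\log\min\{1/\alpha,\,n\},
\]
so that $L=\log n$ when $\alpha=0$.

\begin{theorem}[Main result]\label{thm:main}
For every $F$ and every $0<\alpha_0<1-(1-1/b)^{k-1}$ there is $C$ such that the following holds whenever $0\le\alpha(n)\le\alpha_0$. Every $p\ge CL^{1/s}n^{-1/d}$ is sufficient, and every $p\le C^{-1}L^{1/s}n^{-1/d}$ is insufficient.
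\end{theorem}

When $s<\infty$ we can identify the leading constant. The \emph{type} $\tau$ of a petal $T$ at $v$ is the isomorphism class of $F[T]$ rooted at $v$. Let $v_\tau$, $e_\tau$ and $\aut(\tau)$ be its numbers of vertices, edges and root-preserving automorphisms. A set $\cC$ of types is \emph{blocking} if every vertex of $F$ has a petal whose type is in $\cC$. Define
\[
 \kappa=\kappa(F):=\min_{\cC}\sum_{\tau\in\cC:\ e_\tau=s}\frac1{\aut(\tau)}>0,
\]
where $\cC$ ranges over the blocking sets whose members all have at most $s$ edges.

\begin{theorem}\label{thm:sharp}
If $s<\infty$, then there is $c_0=c_0(F)>0$ such that the following holds for every $\eps>0$. Suppose that $\alpha=0$ or $n^{-c_0}\le\alpha=o(1)$, and let $p^*=(L/\kappa)^{1/s}n^{-1/d}$. Then every $p\ge(1+\eps)p^*$ is sufficient, and every $p\le(1-\eps)p^*$ is insufficient.
\end{theorem}

We note some special cases.
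\begin{itemize}
\item Theorem~\ref{thm:main} with $\alpha=0$ is the conjecture of Johansson, Kahn and Vu, for all $k$.
\item If $F$ is strictly balanced, then $\kappa=b/\aut(F)$, and Theorem~\ref{thm:sharp} with $\alpha=0$ recovers the sharp thresholds of~\cite{Kahn,Riordan,Heckel,BHKMP}. Our proof does not use them.
\item If $F$ is $K_4$ with an added vertex of degree two, then $p^*=(4L)^{1/8}n^{-1/2}$.
\end{itemize}

\subsection{Proof ideas and organisation}
We follow the absorption strategy of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}. The absorbers in~\cite{CHKMM,CHMS} are assembled from pieces of bounded size that use edges of the host. Ours is a single random structure of linear size, and it is allowed to refuse. Sets of $b$ vertices are offered to it one at a time, and it accepts each with probability close to $1$. The vertices of a rejected set are covered individually. This breaks a few copies in an almost perfect tiling, and the vertices so released are offered in turn. As rejections are rare, the process dies out. The host is needed only for the few vertices that the random edges fail to cover.

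The analysis of the absorber uses the planting and truncated second moment argument of Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}, a form of the spread method of~\cite{ALWZ,FKNP}. The idea of bounding the share of factors that contain a given copy comes from~\cite{JKV}, and our union bound over records of the process is in the spirit of Moser and Tardos~\cite{MT}.

Section~\ref{sec:pre} collects the tools and Section~\ref{sec:opt} gives the lower bounds. The absorbing lemma is proved in Section~\ref{sec:abs}, and three covering lemmas in Section~\ref{sec:cov}. These are combined in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

All constants may depend on $F$, and $n$ is sufficiently large. We write $x\ll y$ if $x>0$ is sufficiently small in terms of $y$. Let $V=[n]$ and $p_0=n^{-1/d}$. For nonempty $I\subseteq V(F)$ put
\[
 \rho(I):=|I|-1-e(I)/d\ge0 .
\]
Let $\zeta>0$ be the minimum of $1$, $1/d$ and the positive values of $\rho$. If $p=Kp_0$, then
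\begin{equation}\label{eq:basic}
 n^{|I|-1}p^{e(I)}=n^{\rho(I)}K^{e(I)}.
\end{equation}

\begin{lemma}\label{lem:petal}
Let $T_1,\dots,T_r$ be the petals at $v$, where $r\ge1$, and let $T_v$ be their union.
\begin{enumerate}
\item[(i)] The sets $T_i\setminus\{v\}$ are pairwise disjoint, and no $F[T_i]$ has an isolated vertex.
\item[(ii)] The set $T_v$ is tight, and every edge of $F[T_v]$ lies in some $T_i$.
\item[(iii)] A tight set avoiding $v$ meets at most one $T_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $I\cap J\ne\emptyset$, then $\rho(I\cup J)+\rho(I\cap J)\le\rho(I)+\rho(J)$. So if two sets with $\rho=0$ intersect, their union and intersection have $\rho=0$. By minimality, $T_i\cap T_j=\{v\}$ for $i\ne j$. Deleting an isolated vertex from a tight set would give $\rho=-1$. This proves (i). Also $e(T_v)=d(|T_v|-1)=\sum_ie(T_i)$, which proves (ii). Finally, if a tight set $I\not\ni v$ meets $m\ge1$ petals, then (i) and (ii) give $0=\rho(I\cap T_v)\ge m-1$.
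\end{proof}

We use Janson's inequality in the following form~\cite[Theorems~2.14 and~2.18]{JLR}.

\begin{lemma}\label{lem:janson}
Let $(E_i)$ be a finite family of nonempty subsets of a ground set whose elements are present independently. Let $\Xi$ count the $i$ for which all of $E_i$ is present, let $\mu=\EE\Xi$, and let $\Delta=\sum\PP[E_i\cup E_j\text{ is present}]$, summed over ordered pairs with $E_i\cap E_j\neq\emptyset$, including $i=j$. Then $\operatorname{Var}\Xi\le\Delta$, and
\[
 \PP[\Xi=0]\le\ee^{-\mu^2/\Delta},\qquad \PP[\Xi\le\mu-x]\le\ee^{-x^2/(2\Delta)}\quad(x\ge0).
\]
\end{lemma}

If all the $E_i$ are equally likely to be present, and $E,E'$ are independent uniformly random members of the family, then
\begin{equation}\label{eq:overlap}
 \frac{\Delta}{\mu^2}=\EE\left[\frac{\mathbf 1(E\cap E'\neq\emptyset)}{\PP[E\cap E'\text{ is present}]}\right].
\end{equation}
In our applications the members come from injections defined on vertices of $F$. We fix the first injection and classify the second by its \emph{overlap}, the set $I$ of vertices that it maps into the image of the first. The two then share at most $e(I)$ edges, so only overlaps with $e(I)\ge1$ contribute.

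\begin{lemma}\label{lem:count}
Let $1/K_0\ll\gamma$ and $K_0p_0\le p\le1$. Then a.a.s.\ $G=H^{(k)}(n,p)$ has the following properties.
\begin{enumerate}
\item[(i)] Every set of at least $\gamma n$ vertices contains a copy of $F$.
\item[(ii)] For every $v\in V(F)$ and $X\subseteq V$ with $|X|\le\gamma n$, at most $(b+2)\gamma n^{b-1}p^{e_{F-v}}$ embeddings of $F-v$ in $G$ meet $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F'$ be $F$ or $F-v$, and let $\Lambda=n^{v_{F'}}p^{e_{F'}}$. We may assume that $F'$ has an edge. By~\eqref{eq:basic}, for any $A\subseteq V$, the number of embeddings of $F'$ in $G[A]$ has $\Delta=O(\Lambda^2/(K_0n))$. It is therefore at least its mean minus $\gamma^b\Lambda/2$ with probability at least $1-4^{-n}$. A.a.s.\ this holds for all $A$ at once, which gives (i). By Chebyshev's inequality, a.a.s.\ the total number of embeddings is at most its mean plus $\gamma\Lambda$. Subtracting the count for $A=V\setminus X$ gives (ii).
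\end{proof}

\begin{lemma}\label{lem:rooted}
Let $1\le K\le\log^2n$ and $n/2\le|A|\le n$. Let $w_1,\dots,w_j\notin A$ be distinct, and let $\cC_1,\dots,\cC_j$ be sets of types. In the binomial random $k$-graph of density $p=Kp_0$, count the copies of types in $\cC_i$ with root $w_i$ and all other vertices in $A$, for $i\le j$. Then
\[
 \mu=(1+O(1/n))\sum_{i}\sum_{\tau\in\cC_i}\Big(\frac{|A|}n\Big)^{v_\tau-1}\frac{K^{e_\tau}}{\aut(\tau)},
 \qquad \Delta\le\mu\big(1+O(K^fn^{-\zeta}+K^fj/n)\big).
\]
\end{lemma}

\begin{proof}
The mean follows from~\eqref{eq:basic}. Condition on the presence of a copy $P$. Consider copies $P'$ of a petal $T$ that have overlap $I\subseteq T$ with $P$ and share $e'\ge1$ edges with it. The expected number with a different root is $O(jn^{|T|-1-|I|}p^{e(T)-e'})=O(K^fj/n)$. The expected number with the same root is
\[
 O\big(n^{|T|-|I|}p^{e(T)-e'}\big)=O\big(K^fn^{-\rho(I)-(e(I)-e')/d}\big).
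\]
This is $O(K^fn^{-\zeta})$ unless $I$ is tight and $e'=e(I)$. In that case $I=T$ by the minimality of $T$, so $P'\subseteq P$. Since $P$ is also a copy of a petal, we get $P'=P$.
\end{proof}

\section{Optimality of Theorems~\ref{thm:main} and~\ref{thm:sharp}}\label{sec:opt}

We use the same hosts as~\cite{CHKMM}. For $A\subseteq V$, let $H_A$ consist of all $k$-sets meeting $A$. In an $F$-factor of $H_A\cup G$, all but at most $b|A|$ vertices lie in copies of $F$ contained in $G$.

Given $\alpha_0$ as in Theorem~\ref{thm:main}, choose $\eta<1/b$ with $1-(1-\eta)^{k-1}>\alpha_0$, and take $|A|=\lceil\eta n\rceil$. Then $\delta(H_A)\ge\alpha_0\binom{n-1}{k-1}$. By~\cite[Proposition~3.1]{CHKMM}, for every $\theta>0$ there is $c>0$ such that a.a.s.\ no $F$-tiling in $H^{(k)}(n,cp_0)$ covers $\theta n$ vertices. With $\theta=(1-b\eta)/2$, this shows that $cp_0$ is insufficient. That is the required bound when $s=\infty$ or $L$ is bounded. The remaining lower bounds follow from the next result.

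\begin{proposition}\label{prop:lower}
Let $s<\infty$ and $1/L_0\ll\eps<1$. If $L\ge L_0$, then $p=(1-\eps)(L/\kappa)^{1/s}p_0$ is insufficient.
\end{proposition}

\begin{proof}
Write $p=Kp_0$, and let $\cC$ attain the minimum defining $\kappa$. Call a vertex \emph{bare} if it is not the root of any copy of a type in $\cC$ in $G=H^{(k)}(n,p)$. A bare vertex lies in no copy of $F$ in $G$. The expected number $\mu$ of such rooted copies at a given vertex satisfies
\[
 \mu\le\kappa K^s+O(K^{s-1})\le(1-\eps/2)L .
\]
By Harris's inequality, a vertex is bare with probability at least $\ee^{-\mu/(1-p)}=(1-o(1))\ee^{-\mu}$. By Lemmas~\ref{lem:janson} and~\ref{lem:rooted} with $j=2$, two given vertices are both bare with probability at most $(1+o(1))\ee^{-2\mu}$. As $n\ee^{-\mu}\to\infty$, Chebyshev's inequality shows that a.a.s.\ the number of bare vertices is at least
\[
 \tfrac12n\ee^{-\mu}\ge\tfrac12\ee^{\eps L/2}\max\{\alpha n,1\}>b\lceil\alpha n\rceil .
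\]
If $|A|=\lceil\alpha n\rceil$, then $\delta(H_A)\ge\alpha\binom{n-1}{k-1}$, and a.a.s.\ $H_A\cup G$ has no $F$-factor.
\end{proof}

\section{The Absorbing Lemma}\label{sec:abs}

Fix $p\in(0,1)$ and a set $U$ of size $N=bt$. A \emph{block} is an injection $\varphi\colon V(F)\to U$. We write $V(\varphi)$ and $E(\varphi)$ for the images of $V(F)$ and $E(F)$. An \emph{ordered factor} is a sequence $\sigma=(\varphi_1,\dots,\varphi_t)$ of blocks whose vertex sets partition $U$. There are $N!$ ordered factors, and each has an edge set $E(\sigma)$ of size $ft$. For a $k$-graph $Y$ on $U$, let $Z(Y)$ count the ordered factors with $E(\sigma)\subseteq Y$, and put
\[
 \ell(Y):=\frac{Z(Y)}{N!\,p^{ft}} .
\]

Let $\nu$ be the binomial distribution of density $p$ on $k$-graphs on $U$. The \emph{planted distribution} $\pi_t$ is the law of $Y=W\cup E(\sigma)$, where $W\sim\nu$ and $\sigma$ is an independent uniformly random ordered factor. Any pair $(Y,\sigma)$ with $E(\sigma)\subseteq Y$ has probability $\nu(Y)/(N!\,p^{ft})$. Hence
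\begin{equation}\label{eq:planted}
 \pi_t(Y)=\nu(Y)\ell(Y),
\end{equation}
and, given $Y$, the ordered factor $\sigma$ is uniform among those of $Y$.

A block $\varphi$ is \emph{$D$-rigid} in $Y$ if
\[
 \ell(Y-E(\varphi))<\ell(Y-V(\varphi))/D .
\]
Here we delete only edges on the left, and we delete vertices on the right.

\begin{lemma}\label{lem:flat}
For every $\theta\in(0,1)$ there are $D\ge\ee$ and $K_1$ such that the following holds if $t$ is large and $p\ge K_1N^{-1/d}$. There is an isomorphism-closed family $\mathcal E_t$ with $\pi_t(\mathcal E_t)\le\ee^{-6t}$ such that, for every $Y\notin\mathcal E_t$ with $Z(Y)>0$, the last block of a uniformly random ordered factor of $Y$ is $D$-rigid with probability at most $\theta$.
\end{lemma}

\begin{proof}
Put $\xi=\theta/6$ and $r=\lceil\xi t\rceil$. Let $Y\sim\pi_t$, and let $\sigma=(\varphi_1,\dots,\varphi_t)$ and $\sigma'$ be independent uniformly random ordered factors of $Y$. Write $(N)_b$ for the falling factorial. Call a block $\varphi$ with $E(\varphi)\subseteq Y$ \emph{heavy} if
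\[
 \PP[\varphi_t=\varphi\mid Y]=\frac{Z(Y-V(\varphi))}{Z(Y)}>\frac{D}{2(N)_b\,p^f},
\]
or equivalently if $\ell(Y-V(\varphi))>D\ell(Y)/2$. There are at most $2N^bp^f/D$ heavy blocks. So the number of ordered factors of $Y$ with at least $r$ heavy blocks is at most
\[
 2^t\,(2N^bp^f/D)^r\sum_{|U'|=N-br}Z(Y[U']).
\]
The expectation of the sum under $\nu$ is at most $2^N(N-br)!\,p^{f(t-r)}$. Since $(N)_{br}\ge(N/\ee)^{br}$, for large $D$ we obtain
\begin{equation}\label{eq:heavy}
 \PP[\sigma\text{ has at least $r$ heavy blocks}]\le2^{t+N}(2\ee^b/D)^r\le\ee^{-7t}.
\end{equation}

Next we bound the size of $E(\sigma)\cap E(\sigma')$. Let $J$ be a set of edges of some ordered factor, spanning $x$ vertices and forming $y$ components. Then $|J|\le d(x-y)$ and $x\le k|J|$. An ordered factor containing $J$ has each component inside a single block. So the proportion of all ordered factors on $U$ that contain $J$ is at most
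\[
 t^yb^x/(N)_x\le(\ee b)^xN^{-(x-y)}\le q^{|J|},\qquad\text{where }q:=(\ee b)^kN^{-1/d}.
\]
By~\eqref{eq:planted}, $\PP[\ell(Y)<\ee^{-7t}]\le\ee^{-7t}$. Any triple $(Y,\sigma,\sigma')$ with $E(\sigma)\cup E(\sigma')\subseteq Y$ has probability $\nu(Y)\ell(Y)^{-1}(N!\,p^{ft})^{-2}$. We sum first over $Y$, and then over $\sigma'$ according to $J=E(\sigma)\cap E(\sigma')$. For large $K_1$ this gives
\begin{equation}\label{eq:two}
 \PP\big[\ell(Y)\ge\ee^{-7t},\ |E(\sigma)\cap E(\sigma')|\ge r\big]
 \le\ee^{7t}\sum_{i\ge r}\binom{ft}{i}\Big(\frac qp\Big)^{i}
 \le\ee^{7t}2^{ft}\Big(\frac qp\Big)^r\le\ee^{-7t}.
\end{equation}

Let $\mathcal B$ be the event that $\sigma$ has at least $r$ heavy blocks or shares at least $r$ edges with $\sigma'$. By~\eqref{eq:heavy} and~\eqref{eq:two}, $\PP[\mathcal B]\le3\ee^{-7t}$. Let $\mathcal E_t$ consist of those $Y$ with $\PP[\mathcal B\mid Y]>\xi$. Then $\pi_t(\mathcal E_t)\le3\ee^{-7t}/\xi\le\ee^{-6t}$.

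Condition on some $Y\notin\mathcal E_t$. The blocks of $\sigma$ are exchangeable. Hence $\varphi_t$ is heavy with probability at most $2\xi$, and it shares an edge with $\sigma'$ with probability at most $2\xi$. By Markov's inequality, with probability at least $1-4\xi$ the block $\varphi_t$ is such that at least half of the ordered factors of $Y$ avoid $E(\varphi_t)$. If this holds and $\varphi_t$ is not heavy, then
\[
 \ell(Y-E(\varphi_t))\ge\ell(Y)/2\ge\ell(Y-V(\varphi_t))/D .\qedhere
\]
\end{proof}

\begin{lemma}[Absorbing Lemma]\label{lem:abs}
Let $\gamma,1/K_1\ll\beta<1$. Let $\cT$ be a fixed $F$-tiling with $2m$ copies on vertices of $V$, and let $W=H^{(k)}(n,p)$ with $K_1m^{-1/d}\le p<1$. Suppose that at most $\gamma m$ pairwise disjoint $b$-subsets of $V\setminus V(\cT)$ are offered one at a time. There is a rule that accepts or rejects each offer as it is made, with the following property. If the offers depend only on earlier answers and on randomness independent of $W$, then with probability tending to $1$ as $m\to\infty$,
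\begin{enumerate}
\item[(i)] at most $2\beta\gamma m$ offers are rejected;
\item[(ii)] $W\cup\cT$ has an $F$-tiling covering exactly $V(\cT)$ and the accepted sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:flat} with $\theta=\ee^{-12/\beta}$ to obtain $D$. We may assume that $\gamma\le1/\log D$.

\smallskip\noindent\emph{The rule.}
We maintain a $k$-graph $G\subseteq W\cup\cT$ on a growing set $U$. Initially $U$ is the vertex set of $m$ copies from $\cT$, and $G$ is the union of these copies and $W[U]$. The other $m$ copies are \emph{spare}.

To \emph{test} a $b$-set $S$ disjoint from $U$, reveal the edges of $W[U\cup S]$ that meet $S$. Adding $S$ and these edges to $G$ gives a $k$-graph $G^+$. The test is \emph{passed} if $\ell(G^+)\ge\ell(G)/D$. No vertex will be tested twice, so each test looks only at $k$-sets that have not been revealed before. Its conditional probability of failure, $\phi(G)$, therefore depends only on the isomorphism class of $G$.

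When $S$ is offered, we proceed as follows.
\begin{itemize}
\item While $\phi(G)>\beta$, take an unused spare copy $Q$ and test $V(Q)$. Replace $G$ by $G^+\cup Q$, whatever the result.
\item Once $\phi(G)\le\beta$, test $S$. If it passes, accept $S$ and replace $G$ by $G^+$. Otherwise reject $S$ and leave $G$ unchanged.
\end{itemize}
If a spare copy is needed and none is left, we give up and accept this and all later offers.

Each offer is rejected with conditional probability at most $\beta$, so (i) follows from Chernoff's inequality. Every step preserves $\ell(G)>0$. Hence, unless we give up, a factor of $G$ and the unused spare copies give (ii). It remains to show that we are unlikely to use all $m$ spare copies.

\smallskip\noindent\emph{The transition kernels.}
Record each test by a letter: $1$ or $2$ for a spare copy that passes or fails, and $3$ or $4$ for an offer that passes or fails. Let $P_i(G,G')$ be the probability that a test of the appropriate kind, applied to $G$, has outcome $i$ and leads to $G'$. Here and below, $k$-graphs are taken up to isomorphism. The initial $G$ has law $\pi_m$. We claim that for $t>m$ we have the following pointwise inequalities between measures:
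\begin{equation}\label{eq:kernels}
 \pi_{t-1}P_1\le\pi_t,\qquad
 \pi_{t-1}P_2\le\theta\pi_t+\pi_t|_{\mathcal E_t},\qquad
 \pi_{t-1}P_3\le D\pi_t,\qquad
 \pi_{t-1}P_4\le\pi_{t-1}.
\end{equation}

The last is clear. If $G\sim\pi_{t-1}$, then $Y=G^+\cup Q$ has law $\pi_t$, with $Q$ as the last planted block. This gives the first inequality. If the test of $V(Q)$ fails, then
\[
 \ell(Y-E(Q))\le\ell(G^+)<\ell(G)/D=\ell(Y-V(Q))/D,
\]
so this block is $D$-rigid in $Y$. The second inequality thus follows from Lemma~\ref{lem:flat}. For the third, label the $N=bt$ vertices of $G^+$ uniformly at random. By~\eqref{eq:planted}, the probability of obtaining a given $Y$ with a given set $S$ of new vertices is $\binom Nb^{-1}\nu(Y)\ell(Y-S)$. If the test is passed, this is at most $\binom Nb^{-1}D\pi_t(Y)$. Summing over $S$ proves the claim.

\smallskip\noindent\emph{Counting records.}
There are at most $2m$ tests. Fix a word $i_1\dots i_h$ with $h\le2m$ in which the letter $2$ occurs $a$ times and the letter $3$ occurs at most $\gamma m$ times. However the kinds of test are chosen, the probability that the record begins with this word is at most the total mass of $\pi_mP_{i_1}\cdots P_{i_h}$. No $P_i$ increases total mass. So by~\eqref{eq:kernels} and induction, this mass is at most
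\[
 D^{\gamma m}\big(\theta^a+2m\,\ee^{-6m}\big).
\]
For $a\ge\beta m/2$, this is at most $(2m+1)\ee^{-5m}$. There are at most $2\cdot16^m$ words. Hence, with probability $1-o(1)$, fewer than $\beta m/2$ tests of spare copies fail.

On the other hand, each test of a spare copy fails with conditional probability greater than $\beta$. So the probability that $m$ such tests are made and fewer than $\beta m/2$ fail is at most $\ee^{-\beta m/8}$. Thus all the spare copies are used with probability $o(1)$.
\end{proof}

\section{Covering Lemmas}\label{sec:cov}

Vertices that are not absorbed will be covered one at a time, so we give each vertex its own random edges. A \emph{layer} of density $p$ consists of a \emph{common graph} $G=H^{(k)}(n,p)$ and, for each $w\in V$, a \emph{private graph} $G_w$ that includes each $k$-set through $w$ with probability $p$. All choices are independent. The union of these $k$-graphs can be coupled inside $H^{(k)}(n,(k+1)p)$. A \emph{$w$-copy in $A$} is a copy of $F$ through $w$ whose other vertices lie in $A$, whose edges at $w$ lie in $G_w$, and whose other edges lie in $G$.

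Let $\psi$ be the conditional probability, given $G$, that something fails for $w$. Introduce $j$ new vertices, the \emph{clones} of $w$, each with an independent copy of the private randomness of $w$. Then $\EE\psi^j$ is the probability that all the clones fail, so
\begin{equation}\label{eq:clone}
 \PP[\psi\ge u]\le u^{-j}\,\PP[\text{all $j$ clones fail}].
\end{equation}

The first lemma is the only one that uses the host. One host edge in each petal is enough, and these edges form a matching in the link of $w$. This is why no Tur\'an density appears. Put $c_0:=\zeta/(4b)$.

\begin{lemma}\label{lem:host}
Let $c\ll\eta$ and $n^{-c_0}\le\alpha\le1$. Let $U\subseteq V$ with $|U|\ge\eta n$, and suppose that every $w\in V$ lies in at least $\eta\alpha n^{k-1}$ edges of $H[U\cup\{w\}]$. In a layer of density at least $p_0$, a.a.s.\ the common graph $G$ has the following property. For every $w\in V$ and $X\subseteq U$ with $|X|\le c\alpha n/\log(2/\alpha)$, with conditional probability at least $1-n^{-2}$ there is a copy of $F$ in $H\cup G\cup G_w$ consisting of $w$ and vertices of $U\setminus X$. If $s=\infty$, the same holds with $G\cup G_w$ in place of $H\cup G\cup G_w$.
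\end{lemma}

\begin{proof}
We may take the density to be $p_0$. Fix $v\in V(F)$ with petals $T_1,\dots,T_r$, choosing $v$ with $r=0$ if $s=\infty$. By Lemma~\ref{lem:petal}, we can choose edges $g_i\subseteq T_i$ through $v$, and the sets $g_i\setminus\{v\}$ are disjoint. Let $F^-$ be $F$ without $g_1,\dots,g_r$.

Fix $w$ and $X$, and let $A=U\setminus(X\cup\{w\})$. Let $an^{k-1}$ be the number of ordered $(k-1)$-tuples in $A$ that form an edge of $H$ with $w$. Then $\eta\alpha/2\le a\le1$, so $a^r=\Omega(n^{-\zeta/4})$. Let $\mathcal D$ be the set of injections $V(F)\setminus\{v\}\to A$ that map each $g_i\setminus\{v\}$ to such a tuple. Then $|\mathcal D|=\Omega(a^rn^{b-1})$. A random member of $\mathcal D$ maps a given $I\subseteq V(F)\setminus\{v\}$ into a given $b$-set with probability $O(a^{-r(I)}n^{-|I|})$, where $r(I)$ counts the $g_i$ meeting $I$.

It suffices to find an embedding of $F^-$ that maps $v$ to $w$ and extends a member of $\mathcal D$. This is trivial if $F^-$ has no edges. Otherwise take $j=\lceil n^{1-\zeta/2}\rceil$ clones, and consider all these embeddings at all clones. By~\eqref{eq:basic}, an overlap $I$ contributes to~\eqref{eq:overlap} as follows.
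\begin{itemize}
\item If $v\notin I$ and $I$ is tight, then $r(I)\le1$ by Lemma~\ref{lem:petal}. The contribution is $O(1/(an))$.
\item If $v\notin I$ and $I$ is not tight, the contribution is $O(a^{-r}n^{-1-\zeta})=O(1/n)$.
\item If $v\in I$, then either $I$ is not tight or it contains some $g_i$, which is not an edge of $F^-$. The contribution is $O(j^{-1}a^{-r}n^{-\zeta})=O(1/n)$.
\end{itemize}
So all the clones fail with probability at most $\ee^{-c'\alpha n}$, where $c'=c'(F,\eta)>0$. Since $j\log n=o(\alpha n)$, the bound~\eqref{eq:clone} with $u=n^{-2}$ is at most $\ee^{-c'\alpha n/2}$. There are at most $n\exp(O(c\log(1/c)\alpha n))$ pairs $(w,X)$, and a union bound completes the proof.
\end{proof}

The second lemma sets aside a few vertices and covers the others with a very small probability of failure.

\begin{lemma}\label{lem:poor}
Let $s<\infty$ and $1/K_0\ll\gamma\ll\eta,1/M$. Let $|U|\ge\eta n$, and take a layer of density $p=Kp_0$ with $K_0\le K\le\log^2n$. One can define events ``$w$ is poor'', each determined by $G$, $G_w$ and further independent randomness private to $w$, such that a.a.s.\ $G$ satisfies the following for every $w\in V$.
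\begin{enumerate}
\item[(i)] $\PP[w\text{ is poor}\mid G]\le K^{-5f}$.
\item[(ii)] For every $X\subseteq U$ with $|X|\le\gamma n$,
\[
 \PP[\text{there is no $w$-copy in }U\setminus X\mid G,\ w\text{ is not poor}]\le\ee^{-MK^s}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $v$ such that every tight set containing $v$ spans at least $s$ edges. Put $\lambda=K^s$ and $q=\lambda/(n^{b-1}p^f)$, so that $q\le1$ by~\eqref{eq:basic}. For each $w$ and each injection $x\colon V(F)\setminus\{v\}\to U\setminus\{w\}$, toss a coin with success probability $q$. Call $x$ an \emph{option} for $w$ if its coin succeeds and extending $x$ by $v\mapsto w$ gives a $w$-copy.

Take $j=\lceil\sqrt n\rceil$ clones of $w$ and a set $A\subseteq U\setminus\{w\}$ with $|A|\ge\eta n/3$. We apply Lemma~\ref{lem:janson} to the options of the clones inside $A$, with the coins included in the ground set. Identical pairs contribute $O(1/(jn^{b-1}p^fq))=O(1/(j\lambda))$ to~\eqref{eq:overlap}. For other pairs, an overlap $I\not\ni v$ contributes $O(1/n)$. An overlap $I\ni v$ contributes $O(j^{-1}n^{-\rho(I)}K^{-e(I)})$, which is $O(1/(j\lambda))$ by the choice of $v$. So no clone has an option inside $A$ with probability at most $\ee^{-cj\lambda}$, where $c=c(F,\eta)>0$.

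Put $h=\lceil c\lambda/(4b)\rceil$, and call $w$ \emph{poor} if it does not have $h$ options with pairwise disjoint images. If all the clones are poor, then some set of at most $cj\lambda/4$ vertices meets all their options. A uniformly random subset $A$ of $U\setminus\{w\}$ avoids this set with probability at least $2^{-cj\lambda/4}$. Also, $|A|<\eta n/3$ has probability $\ee^{-\Omega(n)}\le\ee^{-cj\lambda}$. Hence
\[
 \PP[\text{all clones are poor}]\le2^{cj\lambda/4}\cdot2\ee^{-cj\lambda}\le\ee^{-cj\lambda/2}.
\]
By~\eqref{eq:clone}, (i) fails for a given $w$ with probability at most $\ee^{-j}$. So a.a.s.\ it holds for all $w$.

Now fix $G$ satisfying (i) and Lemma~\ref{lem:count}(ii). The expected number of options for $w$ that meet $X$ is at most $(b+2)\gamma\lambda$. Given $G$, injections with disjoint images are options independently of each other. So the probability that $h$ disjoint options all meet $X$ is at most
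\[
 \big(\ee(b+2)\gamma\lambda/h\big)^h\le\ee^{-M\lambda}/2 .
\]
This must happen if $w$ is not poor and has no $w$-copy in $U\setminus X$. Since $w$ is poor with probability at most $1/2$, (ii) follows.
\end{proof}

The third lemma will cover the poor vertices. It is the source of the constant $\kappa$.

\begin{lemma}\label{lem:kappa}
Let $s<\infty$ and $1/K_0\ll\eta\ll\eps$. Let $|U|\ge(1-5\eta)n$, and take a layer of density $p=Kp_0$ with $K_0\le K\le\log^2n$. Then a.a.s.\ $G[U]$ is such that, for every $w\notin U$ and every $X\subseteq U$ with $|X|\le bnK^{-4f}$,
\[
 \PP\big[\text{there is no $w$-copy in }U\setminus X\bigm| G[U]\big]\le\exp(-(1-\eps)\kappa K^s).
\]
\end{lemma}

\begin{proof}
The conditional probability is the same for all $w\notin U$. Put $j=\lceil nK^{-3f}\rceil$, and note that there are at most $\ee^j$ choices of $X$. Fix one, and let $A=U\setminus X$. By~\eqref{eq:clone}, it suffices to show that
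\begin{equation}\label{eq:goal}
 \PP[\text{none of $j$ clones has a copy in }A]\le\exp(-(1-\eps/2)\kappa jK^s).
\end{equation}
Implicit constants in this proof depend only on $F$. We expose the edges on $A$ and the clones in two rounds, $G'$ and $G''$, of densities $(1-\eta)p$ and $\eta p$.

A \emph{flower} with \emph{role} $v\in V(F)$ is an embedding of $F[T_v]$ in $G'$ that maps $v$ to a clone and the other vertices into $A$. Choose a maximal family of flowers that are pairwise disjoint within $A$, with at most $\lceil K^s\rceil$ flowers at each clone. Put $h=\lceil\eta jK^s\rceil$, and note that $jK^s\le2n/K^2$.

\smallskip\noindent\emph{Case 1: the family has at least $h$ members.}
Keep $\lceil h/b\rceil$ flowers with the same role $v$. Consider all extensions of these flowers to $V(F)$ that map $V(F)\setminus T_v$ to vertices of $A$ outside the flowers kept. At least $n/2$ such vertices are available. We ask for the edges of $F$ not contained in $T_v$ to lie in $G''$. If there are no such edges, we already have a copy. Otherwise, an overlap $I$ contributes to~\eqref{eq:overlap} as follows.
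\begin{itemize}
\item For two extensions of the same flower, $I\supseteq T_v$ and we may assume $e(I)>e(T_v)$. As $T_v$ is tight, the contribution is
\[
 O\big(h^{-1}n^{-|I\setminus T_v|}(\eta p)^{-(e(I)-e(T_v))}\big)=O(1/(\eta Kh)).
\]
\item For different flowers at the same clone, $I\cap T_v=\{v\}$. Then $I$ contains no petal at $v$, so it is not tight. The contribution is $O(K^sh^{-1}n^{-\zeta})$.
\item For flowers at different clones, $I\cap T_v=\emptyset$. The contribution is $O(1/(\eta Kn))$.
\end{itemize}
Each bound is $O(1/(\eta Kh))$. So $G''$ extends no flower with probability at most $\exp(-\Omega(\eta Kh))\le\exp(-\kappa jK^s)$.

\smallskip\noindent\emph{Case 2: the family has fewer than $h$ members.}
We show that this case is unlikely. Let $R$ be the set of vertices of $A$ used by the family. At least $(1-\eta)j$ clones $w$ carry fewer than $\lceil K^s\rceil$ flowers, and by maximality every flower at such a $w$ meets $R$. For such a $w$, let $\cC_w$ be the set of types $\tau$ for which some set of at most $b$ vertices of $A$ meets every copy of $\tau$ in $G'$ that is rooted at $w$ and avoids $R$. Then $\cC_w$ is blocking. Indeed, if no petal at some $v$ had its type in $\cC_w$, we could embed these petals greedily, and by Lemma~\ref{lem:petal} they would form a flower avoiding $R$.

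Call a choice of at least $(1-\eta)j$ clones $w$, with a blocking set $\cC_w$ for each, a \emph{pattern}. Its \emph{copies} are the copies in $G'$ of types in $\cC_w$ rooted at $w$, for the chosen clones $w$. There are $\ee^{O(j)}$ patterns. We have shown that in Case~2 there is a pattern whose copies are all met by a set of at most $|R|+O(j)\le2b\eta jK^s$ vertices of $A$.

Form $A'$ by deleting each vertex of $A$ independently with probability $\eta$. In Case~2, with probability at least $\eta^{2b\eta jK^s}$, some pattern has no copy in $A'$. On the other hand, $|A'|<(1-8\eta)n$ has probability at most $\ee^{-2\eta^2n}\le\exp(-\kappa jK^s)$. Fix any larger $A'$ and any pattern. As $K$ is large, every blocking set $\cC$ satisfies $\sum_{\tau\in\cC}K^{e_\tau}/\aut(\tau)\ge\kappa K^s$. So by Lemma~\ref{lem:rooted}, the copies of the pattern in $A'$ have $\mu\ge(1-O(\eta))\kappa jK^s$ and $\Delta\le(1+\eta)\mu$. Lemma~\ref{lem:janson} now gives
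\[
 \PP[\text{Case 2}]\le\eta^{-2b\eta jK^s}\,\ee^{O(j)}\exp(-(1-O(\eta))\kappa jK^s)\le\exp(-(1-\eps/4)\kappa jK^s).
\]
Together with Case~1, this proves~\eqref{eq:goal}.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

All our upper bounds come from one statement.

\begin{proposition}\label{prop:upper}
Let $1/K_0\ll\eps<1$ and $p=Kp_0$ with $K_0\le K\le\log^2n$. Let $\delta(H)\ge\alpha\binom{n-1}{k-1}$. Then a.a.s.\ $H\cup H^{(k)}(n,p)$ has an $F$-factor in each of the following cases:
\begin{enumerate}
\item[(a)] $s=\infty$;
\item[(b)] $s<\infty$ and $(1-\eps)\kappa K^s\ge\log n$;
\item[(c)] $s<\infty$, $\alpha\ge n^{-c_0}$ and $(1-\eps)\kappa K^s\ge\log(1/\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose constants $1/K_0\ll\xi\ll\gamma\ll\eta\ll\eps$, and put $\beta=1/(8b^2)$ and $m=\lfloor\eta n/b\rfloor$. Inside $H^{(k)}(n,p)$ we couple the following independent objects:
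\begin{itemize}
\item binomial random $k$-graphs $G_0$ and $W$ of density $\eta p$;
\item a binomial random $k$-graph $G_1$ of density $(1-(2k+4)\eta)p$;
\item two layers $\mathcal L_2$ and $\mathcal L_3$ of density $\eta p$.
\end{itemize}
We treat (b) and (c) first. Put $u=\exp(-(1-\eps/2)\kappa K^s)$. The construction below is abandoned if one of the stated a.a.s.\ events fails.

\smallskip\noindent\emph{Step 1: poor vertices.}
Choose a uniformly random set $U_2$ of $\lceil\eta n\rceil$ vertices. Apply Lemma~\ref{lem:poor} to $\mathcal L_2$ and $U_2$, with $\eta K$ in place of $K$ and $M=\kappa\eta^{-s}$. Reveal only the common graph and the set $B$ of poor vertices. By Chernoff's inequality, a.a.s.\ $|B|\le nK^{-4f}$. Conditionally on what has been revealed, the private data of different vertices remain independent.

\smallskip\noindent\emph{Step 2: the absorber and the reserve.}
By Lemma~\ref{lem:count}, a.a.s.\ every $\xi n$ vertices contain a copy of $F$ in $G_0$. Choose uniformly at random a sequence of $3m$ disjoint copies in $G_0$ avoiding $U_2\cup B$. The first $2m$ form the tiling $\cT$ for Lemma~\ref{lem:abs}. The last $m$ are declared \emph{provisional}, and we write $U_3$ for their vertex set.

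Everything so far is invariant under permutations of $V$, so $U_3$ is a uniformly random set of size $bm$. In case (c), a given $w$ therefore lies in at least $2\eta^k\alpha n^{k-1}$ edges of $H[U_3\cup\{w\}]$ on average. Exchanging one vertex of $U_3$ changes this count by at most $n^{k-2}$. By the bounded differences inequality for random subsets, the count is below $\eta^k\alpha n^{k-1}$ with probability $\ee^{-\Omega(\alpha^2n)}=o(1/n)$. So a.a.s.\ Lemma~\ref{lem:host} applies to $\mathcal L_3$ and $U_3$, with $\eta^k$ in place of $\eta$. Let $c$ be the resulting constant.

From now on we also choose \emph{final} copies, which are never changed. If a new final copy meets a provisional copy, the latter is discarded and its other vertices become \emph{loose}. For $i\in\{2,3\}$, let $X_i$ be the current set of vertices of $U_i$ lying in no provisional copy. To \emph{rescue} a vertex $w$, we reveal its private graph in $\mathcal L_3$ and cover $w$ by a final copy with its other vertices in $U_3\setminus X_3$, using Lemma~\ref{lem:host}. In case (b), we abandon the construction if a rescue is needed.

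\smallskip\noindent\emph{Step 3: covering $B$.}
Let $U_1=V\setminus(B\cup U_2\cup U_3\cup V(\cT))$, so that $|U_1|\ge(1-5\eta)n$. We use $G_1[U_1]$ as a common graph. The private graph of $w\in B$ consists of the edges of $G_1[U_1\cup\{w\}]$ through $w$. These $k$-graphs are independent, so Lemma~\ref{lem:kappa} applies, and we use it with $\eps/4$ in place of $\eps$.

Take the vertices $w\in B$ in turn. Cover $w$ by a final $w$-copy in the unused part of $U_1$ if possible, and otherwise rescue it. At most $b|B|$ vertices of $U_1$ are ever used, so each $w$ needs a rescue with conditional probability at most $u$.

\smallskip\noindent\emph{Step 4: an almost perfect tiling.}
Greedily tile the uncovered vertices of $U_1\cup U_2$ with provisional copies from $G_0$. Fewer than $\xi n$ remain, and we declare them loose. There are now at most $\xi n+b^2|B|\le2\xi n$ loose vertices, and $|X_2|\le2\xi n$.

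\smallskip\noindent\emph{Step 5: absorption.}
While there are loose vertices, their number is divisible by $b$, and we offer $b$ of them to the rule of Lemma~\ref{lem:abs} for $\cT$ and $W$. These vertices cease to be loose. If they are rejected, we take each of them, $w$, in turn. We reveal its private data in $\mathcal L_2$ and cover it by a final $w$-copy in $U_2\setminus X_2$ if possible, and otherwise we rescue it. We make at most $\lfloor\gamma m\rfloor$ offers. The offered sets are disjoint, and they depend on $W$ only through earlier answers, as Lemma~\ref{lem:abs} requires.

\smallskip\noindent\emph{Analysis.}
A rejection leads to the discarding of at most $b^2$ provisional copies. Hence $|X_2|\le2\xi n+b^3\gamma m\le\gamma n$ throughout. No rejected vertex is poor, and no vertex is treated twice. So by Lemma~\ref{lem:poor}(ii), each rejected vertex needs a rescue with conditional probability at most $\ee^{-\kappa K^s}\le u$. The total number of rescues in Steps~3 and~5 is therefore dominated by $\mathrm{Bin}(n,u)$.

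In case (b) we have $un=o(1)$, so a.a.s.\ no rescue is needed. In case (c) we have $u\le\alpha\exp(-\eps\kappa K^s/2)$ and $\log(2/\alpha)\le1+\kappa K^s$. Since $K\ge K_0$, a.a.s.\ we have throughout
\[
 |X_3|\le b^2(2un+\sqrt n)\le c\alpha n/\log(2/\alpha).
\]
While this bound holds, each rescue fails with conditional probability at most $n^{-2}$. So a.a.s.\ all rescues succeed.

By Lemma~\ref{lem:abs}(i), a.a.s.\ the total number of vertices that are ever loose is at most
\[
 2\xi n+b^3\cdot2\beta\gamma m=2\xi n+b\gamma m/4<b\lfloor\gamma m\rfloor .
\]
Thus Step~5 ends because no loose vertices remain. The final copies, the surviving provisional copies and the tiling from Lemma~\ref{lem:abs}(ii) form an $F$-factor.

In case (a), put $B=U_2=\emptyset$, omit Steps~1 and~3 (defining $U_1$ as before), and rescue every rejected vertex. Lemma~\ref{lem:host} now uses no host edges, so we may apply it with the complete $k$-graph and $\alpha=1$. We have $|X_3|\le b^3\gamma m\le cn$ throughout, and the rest of the argument is unchanged.
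\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dense}, \ref{thm:main} and~\ref{thm:sharp}]
The lower bounds were proved in Section~\ref{sec:opt}. By monotonicity, it suffices to prove each upper bound for the least permitted $p$.

For Theorem~\ref{thm:main}, take $K=CL^{1/s}$ with $C$ large, and note that $L\ge\log(1/\alpha_0)>0$. Apply Proposition~\ref{prop:upper} with $\eps=1/2$. If $s=\infty$, we are in case (a). Otherwise we are in case (c) when $\alpha\ge n^{-c_0}$, and in case (b) when $\alpha<n^{-c_0}$, since then $L\ge c_0\log n$. Theorem~\ref{thm:dense} follows by taking $\alpha$ to be a small constant.

For Theorem~\ref{thm:sharp}, take $K=(1+\eps)(L/\kappa)^{1/s}$. Then $K\to\infty$ and $\kappa K^s\ge(1+\eps)L$. So case (b) or (c) applies, with $\eps/(1+\eps)$ in place of $\eps$.
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{thm:main} gives the order of the threshold for all $\alpha\le\alpha_0$, but Theorem~\ref{thm:sharp} does not give the leading constant for $0<\alpha<n^{-c_0}$. The formula for $p^*$ is not valid throughout that range. For example, let $F=K_3$ and $\alpha=n^{-9/10}$, and let the host be a typical binomial random graph of density $2\alpha$. Since $\alpha=o(p_0)$, this host does not move the sharp threshold of the purely random model, although $L=\frac9{10}\log n$. We leave open the determination of the constant for such sparse hosts.

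We also have not proved the hitting time version of the conjecture suggested in~\cite{JKV}. When $s<\infty$, it is natural to expect that in the random $k$-graph process an $F$-factor a.a.s.\ appears as soon as every vertex lies in a copy of $F$. Our argument reserves a small proportion of the random edges for the absorber, and so it falls short of this.

\begin{thebibliography}{99}

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. \textbf{194} (2021), 795--815.

\bibitem{BTW} J.~Balogh, A.~Treglown and A.~Z.~Wagner, \emph{Tilings in randomly perturbed dense graphs}, Combin. Probab. Comput. \textbf{28} (2019), 159--176.

\bibitem{BFM} T.~Bohman, A.~Frieze and R.~Martin, \emph{How many random edges make a dense graph Hamiltonian?}, Random Structures Algorithms \textbf{22} (2003), 33--42.

\bibitem{BHKMP} F.~Burghart, A.~Heckel, M.~Kaufmann, N.~M\"uller and M.~Pasch, \emph{Sharp thresholds for factors in random graphs}, arXiv:2411.14138.

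\bibitem{CHKMM} Y.~Chang, J.~Han, Y.~Kohayakawa, P.~Morris and G.~O.~Mota, \emph{Factors in randomly perturbed hypergraphs}, arXiv:2008.01031.

\bibitem{CHMS} Y.~Chang, J.~Han, P.~Morris and L.~Sun, \emph{Clique-factors in randomly perturbed hypergraphs}, arXiv:2610.41340.

\bibitem{FKNP} K.~Frankston, J.~Kahn, B.~Narayanan and J.~Park, \emph{Thresholds versus fractional expectation-thresholds}, Ann. of Math. \textbf{194} (2021), 475--495.

\bibitem{GM} S.~Gerke and A.~McDowell, \emph{Non-vertex-balanced factors in random graphs}, arXiv:1304.3000.

\bibitem{HMMMP} M.~Hahn-Klimroth, G.~S.~Maesaka, Y.~Mogge, S.~Mohr and O.~Parczyk, \emph{Random perturbation of sparse graphs}, arXiv:2004.04672.

\bibitem{Heckel} A.~Heckel, \emph{Random triangles in random graphs}, Random Structures Algorithms \textbf{59} (2021), 616--621.

\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

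\bibitem{JKV} A.~Johansson, J.~Kahn and V.~Vu, \emph{Factors in random graphs}, Random Structures Algorithms \textbf{33} (2008), 1--28.

\bibitem{Kahn} J.~Kahn, \emph{Asymptotics for Shamir's problem}, Adv. Math. \textbf{422} (2023), 109019.

\bibitem{KKS} M.~Krivelevich, M.~Kwan and B.~Sudakov, \emph{Cycles and matchings in randomly perturbed digraphs and hypergraphs}, Combin. Probab. Comput. \textbf{25} (2016), 909--927.

\bibitem{MY} G.~Ma and Z.~Yan, \emph{Sharp threshold for Hamilton cycles in randomly perturbed sparse graphs}, arXiv:2605.29553.

\bibitem{MT} R.~A.~Moser and G.~Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM \textbf{57} (2010), Art.~11.

\bibitem{MNSZ} E.~Mossel, J.~Niles-Weed, N.~Sun and I.~Zadik, \emph{A second moment proof of the spread lemma}, arXiv:2209.11347.

\bibitem{Riordan} O.~Riordan, \emph{Random cliques in random graphs and sharp thresholds for $F$-factors}, arXiv:1802.01948.

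\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, \emph{A Dirac-type theorem for $3$-uniform hypergraphs}, Combin. Probab. Comput. \textbf{15} (2006), 229--251.

\end{thebibliography}

\end{document}
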